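\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\HH}{\mathbb H}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\dist}{\operatorname{dist}}

\title{Exact Asymptotics for Surface Subgroups of Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a finite-volume hyperbolic $3$-manifold, closed or cusped, or a closed cubulated hyperbolic manifold of any dimension, and fix a quasi-Fuchsian surface of genus $h$ in $M$. We show that in every sufficiently deep finite cover to which this surface lifts, the number of conjugacy classes of quasi-Fuchsian surface subgroups of genus at most $g$ is asymptotic to
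$2\kappa\,(\lfloor (g-1)/(h-1)\rfloor!)^{2h-2}$,
where $\kappa$ is the number of classes of genus $h$. For $3$-manifolds, and for closed arithmetic manifolds of simplest type in all dimensions, we deduce that the counting conjecture of Kahn--Markovi\'c and Han--Rao--Wan holds in a finite cover, with the explicit constant $1/(e(h-1))$. In these covers, unlike closed geodesics, almost no surfaces are primitive.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Main Results}
Let $M=\HH^n/\Gamma$ be an orientable hyperbolic manifold of finite volume, with $n\geq3$. In this paper, a \emph{surface subgroup} of $\Gamma$ is a subgroup without parabolic elements that is isomorphic to the fundamental group of a closed orientable surface of genus at least $2$. It is \emph{quasi-Fuchsian} if it is convex cocompact. Write $s(g,M)$ for the number of quasi-Fuchsian surface subgroups of genus at most $g$ up to conjugacy, and $n(g,M)$ for their number up to conjugacy and commensurability.

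In dimension $3$, both numbers lie between two functions of the form $(cg)^{2g}$. This was proved by Kahn--Markovi\'c~\cite{KM2} for closed manifolds and by Han--Rao--Wan~\cite{HRW} for cusped ones. The two constants are far apart, and these authors conjecture that
\begin{equation}\label{eq:conj}
\lim_{g\to\infty}\frac1g\sqrt[2g]{n(g,M)}=\lim_{g\to\infty}\frac1g\sqrt[2g]{s(g,M)}=C(M)
\end{equation}
for some constant $C(M)$; in \cite{HRW} the conjecture is made in every dimension. No value of $C(M)$ is predicted there.

We determine the constant, and in fact the asymptotics of $s(g,M)$ itself, after passing to a finite cover. Call $M$ \emph{admissible} if $n=3$, or if $M$ is closed and $\Gamma$ acts properly and cocompactly on a CAT(0) cube complex.

\begin{theorem}\label{thm:main}
Let $M=\HH^n/\Gamma$ be admissible, let $H<\Gamma$ be a quasi-Fuchsian surface subgroup of genus $h$, and let $A>0$. There is a finite-index subgroup $\Gamma_*<\Gamma$ containing $H$ with the following property. If $M'=\HH^n/\Gamma'$ is any finite cover of $M$ with $H<\Gamma'\leq\Gamma_*$, then
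\begin{equation}\label{eq:main}
s(g,M')\sim 2\,s(h,M')\left(\left\lfloor\frac{g-1}{h-1}\right\rfloor!\right)^{2h-2}\qquad\text{as }g\to\infty.
\end{equation}
Moreover, all but a proportion $O(g^{-A})$ of the subgroups counted lie in a surface subgroup of genus $h$, and
\[
n(g,M')=O\big(g^{-A}s(g,M')\big).
\]
Formula \eqref{eq:main} remains true if geometrically infinite surface subgroups are also counted.
\end{theorem}

For example, double a compact hyperbolic $3$-manifold along a totally geodesic boundary of genus $2$. The result has infinitely many finite covers $M'$ with
\[
s(g,M')\sim 2\,s(2,M')\,\big((g-1)!\big)^2 .
\]

Almost all closed geodesics in a hyperbolic manifold, counted by length, are primitive. By Theorem~\ref{thm:main}, the corresponding statement for surfaces counted by genus fails in every commensurability class of finite-volume hyperbolic $3$-manifolds. Our second result shows that the loss is only polynomial.

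\begin{theorem}\label{thm:lower}
In Theorem~\ref{thm:main}, suppose that $\Gamma$ has a quasi-Fuchsian surface subgroup $H'$ with $H\cap H'$ infinite cyclic. Then for each $M'$ there is $B>0$ such that $n(g,M')\geq g^{-B}s(g,M')$ for all sufficiently large $g$.
\end{theorem}

\begin{corollary}\label{cor:conj}
Let $M$ be a finite-volume hyperbolic $3$-manifold, or a closed arithmetic hyperbolic $n$-manifold of simplest type. There are an integer $h\geq2$ and infinitely many finite covers $M'$ of $M$ for which \eqref{eq:conj} holds with
\[
C(M')=\frac{1}{e(h-1)}.
\]
Here $h$ is the least genus of a surface subgroup of $\pi_1(M')$.
\end{corollary}

Passing to a cover is essential to our method. We do not prove \eqref{eq:conj} for an arbitrary manifold.

\subsection*{Related Results}
Quasi-Fuchsian surfaces exist in closed hyperbolic $3$-manifolds by Kahn--Markovi\'c~\cite{KM1}, and in closed hyperbolic manifolds of higher dimension by Hamenst\"adt~\cite{Ham} and Kahn--Rao~\cite{KR}. In cusped $3$-manifolds they were found by Masters--Zhang~\cite{MZh}, and nearly Fuchsian ones by Kahn--Wright~\cite{KW}. The counting problem originates with Masters~\cite{Mas}. The finite covers of a single surface were counted by M\"uller--Puchta~\cite{MP}. Their formula is the source of the right side of \eqref{eq:main}, and our task is to show that all other surfaces together are negligible.

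The closest earlier result is due to Kahn--Markovi\'c--Smilga~\cite{KMS}. They consider only $(1+\epsilon)$-quasi-Fuchsian surfaces, in a closed $3$-manifold containing a totally geodesic surface. They prove that, as $\epsilon\to0$, most of the area of a random such surface lies near the totally geodesic locus. We use their idea that a surface which is spread out in $M$ can be assembled in few ways. They obtain the spreading from Ratner's theorem. Our surfaces need not be nearly geodesic, so we obtain it from an isoperimetric inequality. An asymptotic formula also requires us to exclude surfaces that differ from a cover on a small fraction of their area, and this calls for a count that is sharp up to polynomial factors.

\subsection*{Proof Outline}
We first pass to a cover in which the convex core of $H$ has a wide collar and all short loops come from $H$. Any surface $S$ in this cover splits as $X\cup Y$, where $X$ is carried by $H$ and $Y$ has no non-peripheral simple curve carried by $H$. Put $N=-\chi(S)$ and $k=-\chi(Y)$. The boundary of $Y$ is very short compared with $k$, and only a small fraction of $Y$ lies near any given point.

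We count the possibilities for $Y$ with a spanning tree, as in \cite{KM2,KMS}, and those for $X$ with characters of symmetric groups. When the two counts are multiplied, each unit of Euler characteristic in $Y$ costs a factor that is at most $1/2$, and also at most a constant times $\sqrt{k/N}$. Since $k$ is large whenever $Y$ is nonempty, Theorem~\ref{thm:main} follows.

For Theorem~\ref{thm:lower}, we attach one fixed cover of $H'$ to a varying cover of $H$. The upper bound then shows that almost all of the resulting subgroups are maximal.

\subsection*{Future Work}
All the constants found here come from a single surface, which suggests the following.

\begin{question}
Is there a finite-volume hyperbolic manifold with $n(g,M)/s(g,M)\to1$? Is there one for which \eqref{eq:conj} holds and $1/(eC(M))$ is not an integer?
\end{question}

\subsection*{Organization}
Section~\ref{sec:cover} constructs $\Gamma_*$. Section~\ref{sec:upper} contains the main estimate, and Section~\ref{sec:asymp} deduces Theorem~\ref{thm:main}. Theorem~\ref{thm:lower} and Corollary~\ref{cor:conj} are proved in Section~\ref{sec:lower}.

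\section{Isolating a Surface Subgroup}\label{sec:cover}

Fix $M$ and $H$ as in Theorem~\ref{thm:main}. Let $Q\subset\HH^n$ be the convex hull of the limit set of $H$, and fix $o\in Q$. Let $\sys(M)>0$ be the length of a shortest closed geodesic in $M$. Admissibility is used only through the following known results.

\begin{theorem}\label{thm:sep}
Let $M=\HH^n/\Gamma$ be admissible.
\begin{enumerate}
\item Every convex cocompact subgroup of $\Gamma$ is a retract of a finite-index subgroup. In particular, it is an intersection of finite-index subgroups \cite{Agol,Wise,HW,CDW}.
\item Every finite-index subgroup of $\Gamma$ is conjugacy separable: any two non-conjugate elements remain non-conjugate in some finite quotient \cite{Agol,HWZ,MZ}.
\end{enumerate}
\end{theorem}

The way we combine (1) and (2) below follows Ribes--Zalesskii~\cite{RZ}.

\begin{lemma}\label{lem:cover}
For every $R\geq1$ there are finite-index subgroups $\Gamma_*\leq\Gamma_0$ of $\Gamma$, both containing $H$, such that:
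\begin{itemize}
\item[(I1)] $\dist(Q,\gamma Q)>2R$ for all $\gamma\in\Gamma_0\setminus H$;
\item[(I2)] for each $x\in\Gamma o$, the elements of $\Gamma_*$ that move $x$ by at most $2R$ all lie in a single $\Gamma_0$-conjugate of $H$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $\rho\geq R$ so that a point moved at most $2R$ by a loxodromic element of $\Gamma$ lies within $\rho$ of its axis. Since $Q/H$ is compact, the elements $\gamma\in\Gamma\setminus H$ with $\dist(Q,\gamma Q)\leq2\rho$ form finitely many double cosets $H\gamma H$. By Theorem~\ref{thm:sep}(1), some finite-index subgroup $\Gamma_0\supset H$ avoids them and has a retraction $r\colon\Gamma_0\to H$. This gives (I1).

The elements of $\Gamma_0$ that move some point of $\Gamma o$ by at most $2R$ form finitely many $\Gamma_0$-conjugacy classes. Let $u_1,\dots,u_t$ represent the classes that do not meet $H$. Then $u_i$ is not conjugate to $r(u_i)$. Choose a homomorphism $\phi$ from $\Gamma_0$ onto a finite group in which each of these pairs remains non-conjugate, and set
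\[
\Gamma_*=\{\gamma\in\Gamma_0:\phi(\gamma)=\phi(r(\gamma))\}.
\]
This finite-index subgroup contains $H$ and contains no $\Gamma_0$-conjugate of any $u_i$. Hence a nontrivial element of $\Gamma_*$ that moves $x\in\Gamma o$ by at most $2R$ lies in $yHy^{-1}$ for some $y\in\Gamma_0$. Its axis lies in $yQ$, so $\dist(x,yQ)\leq\rho$. At most one coset $yH$ has this property, which proves (I2).
\end{proof}

By (I1), $H$ is malnormal in $\Gamma_0$, because the axis of a nontrivial element of $H\cap\gamma H\gamma^{-1}$ lies in $Q\cap\gamma Q$. Put $M_*=\HH^n/\Gamma_*$.

\begin{definition}
A subgroup of $\Gamma_*$ is \emph{carried} if it lies in a $\Gamma_0$-conjugate of $H$. We use the same word for a curve or connected surface mapped to $M_*$ whose fundamental group has carried image. A surface subgroup of $\Gamma_*$ is \emph{exceptional} if it is not carried.
\end{definition}

\section{The Upper Bound}\label{sec:upper}

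The \emph{complexity} of a surface is minus its Euler characteristic. Set
\[
q=2h-2,\qquad \Phi(N)=\Big(\frac{N}{eq}\Big)^N .
\]
Let $E(N)$ be the number of $\Gamma$-conjugacy classes that contain an exceptional subgroup of complexity $N$.

\begin{theorem}\label{thm:upper}
Let $k_0$ be a positive integer. If $R$ is sufficiently large, then $E(N)=0$ for $N<k_0$, and
\[
E(N)=O\big(N^{q-k_0/2}\,\Phi(N)\big)\qquad\text{as }N\to\infty .
\]
\end{theorem}

Throughout this section, $C$ denotes a constant that may change from line to line and depends only on $M$ and $H$. It is important that it does \emph{not} depend on $R$, $\Gamma_0$ or $\Gamma_*$.

\subsection{Decomposing an Exceptional Surface}
Let $G<\Gamma_*$ be exceptional, represented by a $\pi_1$-injective map $S\to M_*$ of a closed surface of complexity $N$. Choose a maximal collection of disjoint, pairwise non-parallel, essential simple closed curves in $S$ that are carried. The collection may be empty. Remove an open annular neighborhood of each curve. Let $Y=\bigsqcup Y_j$ be the union of the remaining pieces that are not carried, and let $X$ be the closure of $S\setminus Y$.

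Each component of $X$ is carried. Indeed, by malnormality, each lift of one of its pieces to the universal cover of $S$ determines a unique coset $yH\subset\Gamma_0$, and adjacent lifts determine the same coset. The stabilizer of a lifted component therefore fixes this coset. In particular $Y\neq\varnothing$. By maximality,
\begin{equation}\label{eq:max}
\text{every essential carried simple closed curve in $Y_j$ is peripheral.}
\end{equation}
Let $k_j\geq1$ be the complexity of $Y_j$ and $b_j$ the number of its boundary components. Put $k=\sum k_j$ and $b=\sum b_j$, so that $X$ has complexity $N-k$.

Since $G$ has no parabolics, $Y_j$ can be pleated. That is, there are a hyperbolic metric with geodesic boundary on $Y_j$ and a $1$-Lipschitz map $f\colon Y_j\to M_*$, in the given homotopy class, that sends each boundary component locally isometrically onto a closed geodesic. One obtains $f$ by spinning an ideal triangulation around a pants decomposition \cite[Chapter 8]{Thu}, and this works in every dimension. Closed geodesics in $Y_j$ have length at least $\sys(M)$. Let $\ell_j$ be the length of $\partial Y_j$, and put $\ell=\sum\ell_j$.

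\begin{lemma}\label{lem:collar}
The boundary of $Y_j$ has an embedded collar of width $R$. Consequently $\ell_j\leq Ce^{-R}k_j$ and $b_j\leq Ce^{-R}k_j$.
\end{lemma}

\begin{proof}
Otherwise a shortest essential arc $\alpha$ in $Y_j$ has length at most $2R$. It is simple. A regular neighborhood of $\alpha$ and the boundary curves it meets is an essential pair of pants $P$.

Lift $f(\alpha)$ to $\HH^n$. Its endpoints lie on the axes of two boundary elements $c,c'$, and each axis lies in a $\Gamma_0$-translate of $Q$. By (I1) these translates coincide, so $c,c'\in yHy^{-1}$ for one $y\in\Gamma_0$. If $\alpha$ joins different boundary curves, then $\pi_1(P)=\langle c,c'\rangle$. If not, then $\pi_1(P)=\langle c,t\rangle$ with $c'=tct^{-1}$, and $t\in yHy^{-1}$ by malnormality. In both cases $P$ is carried. By \eqref{eq:max}, all its boundary curves are peripheral, so $P$ is a deformation retract of $Y_j$. This is impossible, since $Y_j$ is not carried.

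Comparing areas gives $\ell_j\sinh R\leq2\pi k_j$. Also $b_j\leq\ell_j/\sys(M)$.
\end{proof}

Let $\Omega=\Gamma_*\backslash\Gamma$, which we identify with the image of $\Gamma o$ in $M_*$.

\begin{lemma}\label{lem:spread}
For $\omega\in\Omega$ and $0<D<R-2$,
\[
\Area\{y\in Y_j:\dist(f(y),\omega)\leq D\}\leq Ce^{(D-R)/2}k_j .
\]
\end{lemma}

\begin{proof}
Choose a smooth function $\psi$ on $Y_j$ with $|\nabla\psi|\leq2$ that differs from $\dist(f(\cdot),\omega)$ by at most $1$. Let $a(t)=\Area\{\psi\leq t\}$. Let $t<R-1$ be a regular value of $\psi$ and of $\psi|_{\partial Y_j}$, and let $Z$ be a component of $\{\psi\leq t\}$.

The set $f(Z)$ lies in the ball of radius $R$ about $\omega$. The image of the fundamental group of this ball is generated by loops at $\omega$ of length at most $2R$. So $Z$ is carried, by (I2). By \eqref{eq:max}, each boundary curve of $Z$ is null-homotopic or peripheral. After filling in complementary disks, $Z$ thus becomes a disk, an annulus, or a deformation retract of $Y_j$. The last case does not occur, since $Y_j$ is not carried.

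Hence $Z$ lifts to $\HH^2$ or to a cyclic quotient of $\HH^2$. There the gradient of a Busemann function gives a unit vector field of divergence $1$, so the area of $Z$ is at most its perimeter. Summing over components and using the coarea formula, we get
\[
a(t)\leq\operatorname{length}\{\psi=t\}+\ell_j\leq2a'(t)+\ell_j
\]
for almost every $t<R-1$. The function $a$ is nondecreasing and bounded by $2\pi k_j$. Integrating from $D+1$ to $R-1$ gives $a(D+1)\leq\ell_j+2\pi k_je^{(D+2-R)/2}$. Now apply Lemma~\ref{lem:collar}.
\end{proof}

\subsection{Counting the Part Not Carried by $H$}
There is $\sigma\in(0,1)$, depending only on $\sys(M)$, such that $Y_j$ has a geodesic triangulation with edges of length at most $1$ and with $\sigma$-separated vertices. To see this, space points along $\partial Y_j$ at distances between $\sigma$ and $1.1\sigma$, extend them to a maximal $\sigma$-separated set, and take a Delaunay triangulation, as in \cite[Lemma 2.1]{KM2}. There are at most $Ck_j$ edges, and each vertex has degree at most $C$.

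As in \cite{HRW}, we discard the part of the triangulation that enters the cusps. Fix a neighborhood $U$ of the cusps of $M$, with compact complement, whose $2$-neighborhood is a disjoint union of horoball quotients missing the image of $Q$. (Take $U=\varnothing$ if $M$ is closed.) Call a vertex \emph{deep} if it maps into $U$. No boundary vertex is deep. Take a regular neighborhood of the full subcomplex on the deep vertices. Since $G$ has no parabolics, each of its components has trivial image in $\pi_1(Y_j)$, and so lies in a disk bounded by one of its boundary curves. The maximal such disks are disjoint. Their complement is a regular neighborhood of a connected subcomplex with no deep vertices. Let $\mathcal G_j$ be the $1$-skeleton of this subcomplex. Then $\mathcal G_j$ contains $\partial Y_j$, and its complementary regions are open disks.

Let $\tilde f$ be the $G$-equivariant lift of $f$ to the preimage of $Y$ in the universal cover of $S$. For each lift $\tilde v$ of a vertex $v$ of $\mathcal G_j$, choose $G$-equivariantly an element $\gamma_{\tilde v}\in\Gamma$ with
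\[
\dist(\tilde f(\tilde v),\gamma_{\tilde v}o)\leq D_0 .
\]
Here $D_0$ depends only on $M$ and $H$. If $\tilde v$ lies on a boundary line whose stabilizer is in $yHy^{-1}$, with $y\in\Gamma_0$, then $\tilde f(\tilde v)\in yQ$, and we choose $\gamma_{\tilde v}\in yH$.

Label an oriented edge with lift $\tilde u\tilde v$ by $\gamma_{\tilde u}^{-1}\gamma_{\tilde v}$. The labels lie in a fixed finite subset of $\Gamma$, and the labels on $\partial Y$ lie in $H$. Call $\Gamma_*\gamma_{\tilde v}\in\Omega$ the \emph{position} of $v$. The disks of radius $\sigma/2$ about the vertices are disjoint. So Lemma~\ref{lem:spread}, with $D=D_0+1$, gives a number $\delta=Ce^{-R/2}$ such that
\begin{equation}\label{eq:delta}
\text{at most $\delta k_j$ half-edges of $\mathcal G_j$ are attached at any given position.}
\end{equation}
In particular $k\geq k_j\geq1/\delta$. From now on $R$ is so large that $\delta\leq1$ and $b_j\leq k_j/6$.

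Mark one vertex $v_c$ on each component $c$ of $\partial Y$. The \emph{outer datum} of $G$ is the edge-labeled graph $\bigsqcup\mathcal G_j$ with its $b$ marked vertices. Positions are not part of the datum. For each isomorphism type of outer datum, fix an ordering of the marked vertices.

\begin{lemma}\label{lem:outer}
Suppose $2^{\delta N}\geq|\Omega|$, and put $\mu=\min(k,\delta N)$. For given $N$, $k$ and $b$, at most $C^k\mu^{k-b}$ outer data occur.
\end{lemma}

\begin{proof}
Cap off $Y_j$ with disks. The genus $p$ of the resulting closed surface satisfies $2p=k_j-b_j+2$. Choose a spanning tree $T$ of $\mathcal G_j$, and a spanning tree of the dual graph that crosses no edge of $T$. Exactly $2p$ edges neither belong to $T$ nor are crossed by the dual tree. Call them \emph{handles}. The complement of $T$ and the handles is a single disk, in which the remaining edges are disjoint chords. Therefore the marked labeled graph $\mathcal G_j$ is determined by:
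\begin{enumerate}
\item the rooted plane tree $T$ with all other half-edges attached to it, together with the labels, the marks, and the set of half-edges that belong to handles;
\item the pairing of these $4p$ half-edges;
\item a non-crossing pairing of the remaining half-edges.
\end{enumerate}
By the Catalan bound, there are at most $C^{k_j}$ choices for (1) and (3).

If $k_j\leq\delta N$, we bound the number of choices for (2) by $(4p)^{2p}\leq C^{k_j}k_j^{k_j-b_j}$, and note that $k_j\leq\mu$.

If $k_j>\delta N$, we first choose the position of the root, in at most $|\Omega|\leq2^{k_j}$ ways. The labels then determine the position of every vertex, and also the position of the partner of every half-edge. By \eqref{eq:delta}, there are at most $(\delta k_j)^{2p}\leq C^{k_j}(\delta k_j)^{k_j-b_j}$ choices for (2), and $\delta k_j\leq\mu$.

In both cases there are at most $C^{k_j}\mu^{k_j-b_j}$ possibilities for $\mathcal G_j$. There are at most $4^k$ possible lists of pairs $(k_j,b_j)$, so the lemma follows by multiplying over $j$.
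\end{proof}

\subsection{Counting the Part Carried by $H$}
A bound of the form $(CN)^{N-k}$ is not enough for $X$, because we need the correct exponential rate. We use two standard facts about the irreducible characters $\chi$ of the symmetric group $\Sym(v)$. The first is Frobenius' formula: for $p\geq1$ and $\tau\in\Sym(v)$,
\begin{equation}\label{eq:frob}
\#\Big\{(\sigma_1,\dots,\sigma_{2p}):\prod_{i=1}^p[\sigma_{2i-1},\sigma_{2i}]=\tau\Big\}
=(v!)^{2p-1}\sum_\chi\frac{\chi(\tau)}{\chi(1)^{2p-1}}.
\end{equation}
The second \cite{MP,LS} is that
\begin{equation}\label{eq:zeta}
\sum_\chi\chi(1)^{-2}\longrightarrow2\qquad\text{as }v\to\infty.
\end{equation}
Since $|\chi(\tau)|\leq\chi(1)$, for $p\geq2$ the number in \eqref{eq:frob} is at most a universal constant times $(v!)^{2p-1}$.

Identify $H$ with $\pi_1(\Sigma)$, where $\Sigma$ is a closed surface with its standard cell structure: one vertex, edges $a_1,\dots,a_{2h}$, and one face. Every cover of $\Sigma$ inherits a cell structure with labeled edges. We describe $X$ by a finite subcomplex of a cover, that is, by a tiled surface in the sense of Magee--Puder~\cite{MaPu}. Note that the map from $X$ to $\Sigma$ need not be homotopic to an immersion.

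For each component $X_i$ of $X$, choose a lift to the universal cover of $S$. Its stabilizer is $y_iJ_iy_i^{-1}$, with $y_i\in\Gamma_0$ and $J_i<H$ free of finite rank. Let $\Sigma_i$ be the cover of $\Sigma$ with group $J_i$. Its vertex set is $J_i\backslash H$. For each boundary curve $c$ of $X_i$, take a lift $\tilde v_c$ of $v_c$ on the boundary of the chosen lift of $X_i$, and mark the vertex
\[
z_c=J_i\,y_i^{-1}\gamma_{\tilde v_c}
\]
of $\Sigma_i$. Write each label along $c$ as a shortest word in the $a_i^{\pm1}$. This gives a closed edge path $w_c$ at $z_c$, representing the class of $c$ in $J_i$. The paths $w_c$ have total length at most $C\ell$. Let $W_i$ be the union of those in $\Sigma_i$, and let $K_i$ be the union of $W_i$ with all relatively compact components of $\Sigma_i\setminus W_i$.

\begin{lemma}\label{lem:core}
The finite complex $K_i$ is a deformation retract of $\Sigma_i$.
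\end{lemma}

\begin{proof}
Let $O$ be a component of $\Sigma_i\setminus W_i$ that is not relatively compact. It suffices to show that $O$ is an annular neighborhood of a single end. Suppose not. Every component of $W_i$ contains an essential loop, so $O$ contains a properly embedded line that does not cut off a half-plane from $\Sigma_i$. Cutting along this line gives a nontrivial splitting of $J_i\cong\pi_1(X_i)$ over the trivial group in which all boundary elements are elliptic. A compact orientable surface has no such splitting.
\end{proof}

The \emph{inner datum} of $G$ is the labeled complex $K=\bigsqcup K_i$ with its $b$ marked vertices $z_c$, ordered like the $v_c$.

\begin{lemma}\label{lem:determine}
The outer and inner data determine $G$ up to conjugacy in $\Gamma$.
\end{lemma}

\begin{proof}
Attach the $1$-skeleton of $K$ to $\bigsqcup\mathcal G_j$ by identifying each $z_c$ with $v_c$. We claim that the labels of the closed paths at a vertex of this graph form a conjugate of $G$. Assign to a path in $S$ that lifts to a path from $\tilde u$ to $\tilde v$ the element $\gamma_{\tilde u}^{-1}\gamma_{\tilde v}$. Loops at a vertex then give a conjugate of $G$. Every loop is homotopic to a concatenation of edge paths in the $\mathcal G_j$ and paths in the $X_i$ between marked vertices. The paths in $X_i$ from $v_c$ to $v_{c'}$ give exactly the set $\gamma_{\tilde v_c}^{-1}y_iJ_iy_i^{-1}\gamma_{\tilde v_{c'}}$. By Lemma~\ref{lem:core}, this is also the set of labels of paths in $K_i$ from $z_c$ to $z_{c'}$.
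\end{proof}

By Lemma~\ref{lem:collar}, we may take $R$ so large that $\bigsqcup W_i$ has at most $k/(12h)$ vertices.

\begin{lemma}\label{lem:inner}
For given $N$, $k$ and $b$, the number of inner data that occur is at most
\[
C^k\,N^{q}\,\Phi(N)\,N^{b-k}\,(N/k)^{k/3}.
\]
\end{lemma}

\begin{proof}
If $X$ is empty, then $k=N$ and $b=0$, and the bound is at least $1$ once $C\geq eq$. Assume that $X$ is nonempty.

Suppose that $K$ has $v$ vertices, $v-u_i$ edges labeled $a_i$ for $1\leq i\leq2h$, and $v-u_0$ faces. In a cover of $\Sigma$, each vertex is the initial vertex of one $a_i$-edge, and is the base vertex of one face. All cells at a vertex of $K_i\setminus W_i$ belong to $K_i$. Hence $0\leq u_i\leq k/(12h)$ for $0\leq i\leq 2h$. Put $u=u_1+\dots+u_{2h}\leq k/6$. By Lemma~\ref{lem:core}, $\chi(K)=\chi(X)$, that is,
\begin{equation}\label{eq:euler}
qv-u+u_0=N-k.
\end{equation}
In particular $N-2k\leq qv\leq N$. There are at most $C^k$ choices for the $u_i$, and they determine $v$. Fix them.

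Each component of $K$ has a marked vertex, so the datum has no nontrivial automorphisms, and its vertices can be numbered in $v!$ distinct ways. After numbering, the $a_i$-edges form a partial injection of $\{1,\dots,v\}$, which extends to a permutation $\sigma_i$ in $u_i!$ ways. The product of commutators $\tau$ of $\sigma_1,\dots,\sigma_{2h}$ fixes the base vertices of all faces of $K$.

Conversely, a numbered datum together with such extensions is determined by the following choices.
\begin{itemize}
\item The set of base vertices of faces, and $\tau$: at most $\binom{v}{u_0}u_0!\leq v^{u_0}$ choices.
\item The permutations $\sigma_i$, given $\tau$: at most $C(v!)^{q+1}$ choices, by \eqref{eq:frob} and \eqref{eq:zeta}.
\item The domains of the partial injections: at most $\prod_{i\geq1}v^{u_i}/u_i!$ choices.
\item The marked vertices: $v^b$ choices.
\end{itemize}
Divide by $v!\prod_{i\geq1}u_i!$, and use $v!\leq ev(v/e)^v$ and \eqref{eq:euler}. The number of data is at most
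\[
C(v!)^q\,v^{u_0+b-u}\prod_{i=1}^{2h}\Big(\frac{v^{u_i}}{u_i!}\Big)^2
\leq C\,v^q\,e^{-qv}\,v^{N-k+b}\prod_{i=1}^{2h}\Big(\frac{v^{u_i}}{u_i!}\Big)^2 .
\]
Since $N-2k\leq qv\leq N$, we have $e^{-qv}v^{N-k}\leq C^k\Phi(N)N^{-k}$. Also
\[
\frac{v^{u_i}}{u_i!}\leq\Big(\frac Nk\Big)^{u_i}\frac{k^{u_i}}{u_i!}\leq\Big(\frac Nk\Big)^{u_i}e^k,
\]
so the last product is at most $C^k(N/k)^{2u}\leq C^k(N/k)^{k/3}$.
\end{proof}

\subsection{Combining the Two Counts}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Let $N$ be so large that Lemma~\ref{lem:outer} applies. Recall that $b\leq k/6$ and $\mu\leq k\leq N$. By Lemmas~\ref{lem:outer}, \ref{lem:determine} and~\ref{lem:inner}, and after summing over $b$, the number of classes with a given value of $k$ is at most
\[
C_1^k\,N^q\,\Phi(N)\Big(\frac\mu N\Big)^{5k/6}\Big(\frac Nk\Big)^{k/3}
\leq N^q\,\Phi(N)\Big(C_1\sqrt{\mu/N}\Big)^k .
\]
The constant $C_1$ does not depend on $R$. We may therefore choose $R$ so large that $C_1\sqrt\delta\leq1/2$ and $1/\delta\geq k_0$. Then every exceptional subgroup has $N\geq k\geq k_0$. Since $\mu/N=\min(k/N,\delta)$,
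\[
\sum_{k=k_0}^N\Big(C_1\sqrt{\mu/N}\Big)^k\leq\sum_{k\geq k_0}\Big(C_1\sqrt{k/N}\Big)^{k_0}2^{k_0-k}=O\big(N^{-k_0/2}\big).\qedhere
\]
\end{proof}

\section{The Asymptotic Formula}\label{sec:asymp}

Fix an integer $k_0\geq64q+2A$, and fix $R$, $\Gamma_0$ and $\Gamma_*$ as in Theorem~\ref{thm:upper}. Let $\Gamma'$ be a finite-index subgroup with $H<\Gamma'\leq\Gamma_*$. From now on, constants may depend on all of these choices.

A $\Gamma$-conjugacy class contains at most $[\Gamma:\Gamma']$ conjugacy classes of subgroups of $\Gamma'$. So the number $E'(N)$ of $\Gamma'$-conjugacy classes of exceptional subgroups of $\Gamma'$ of complexity $N$ satisfies
\begin{equation}\label{eq:Eprime}
E'(N)=O\big(N^{-q-A}\Phi(N)\big),\qquad E'(N)=0\ \text{ for }N<64q.
\end{equation}

By \eqref{eq:frob} and \eqref{eq:zeta}, there is a universal constant $C_0$ such that
\begin{equation}\label{eq:subgroups}
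\text{a surface group of complexity $m$ has at most $C_0\,j\,(j!)^m$ subgroups of index $j$.}
\end{equation}
M\"uller--Puchta~\cite{MP} proved that $H$ has $(2+o(1))\,d\,(d!)^q$ subgroups of index $d$. Equivalently, almost all of the $(2+o(1))(d!)^{q+1}$ homomorphisms $H\to\Sym(d)$ are transitive.

\begin{lemma}\label{lem:classes}
The number of conjugacy classes of subgroups of index at most $d$ in $H$ is $(2+o(1))(d!)^q$.
\end{lemma}

\begin{proof}
A self-normalizing subgroup of index $d$ has exactly $d$ conjugates. Any other subgroup of index $d$ is normal of prime index $p$ in a subgroup of index $d/p$, which has $qd/p+2$ generators. By \eqref{eq:subgroups}, there are at most $C^d(\lfloor d/2\rfloor!)^q=o((d!)^q)$ such subgroups. The subgroups of index less than $d$ also number $o((d!)^q)$, since $q\geq2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $N=2g-2$ and $d=\lfloor N/q\rfloor=\lfloor(g-1)/(h-1)\rfloor$. By Stirling's formula,
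\begin{equation}\label{eq:stirling}
C^{-1}N^{-q}\,\Phi(N)\leq(d!)^q\leq CN^q\,\Phi(N).
\end{equation}
Summing \eqref{eq:Eprime}, we find that there are $O(N^{-A}(d!)^q)$ classes of exceptional subgroups of genus at most $g$.

Let $y_1,\dots,y_r$ represent the double cosets in $\Gamma'\backslash\Gamma_0/H$. Put $H_i=\Gamma'\cap y_iHy_i^{-1}$, and let $t_i$ be its index in $y_iHy_i^{-1}$. By malnormality, the $\Gamma'$-conjugacy classes of carried surface subgroups correspond bijectively to pairs consisting of an index $i$ and a conjugacy class of finite-index subgroups of $H_i$. All these subgroups are quasi-Fuchsian.

Each $i$ with $t_i=1$ contributes $(2+o(1))(d!)^q$ classes of genus at most $g$, by Lemma~\ref{lem:classes}. Each $i$ with $t_i\geq2$ contributes at most $N^{C}2^{-N}\Phi(N)$ classes for large $N$, by \eqref{eq:subgroups} and Stirling's formula. Exceptional subgroups have complexity greater than $q$. So $h$ is the least genus of a surface subgroup of $\Gamma'$, and the number of indices with $t_i=1$ is $s(h,M')\geq1$.

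This proves \eqref{eq:main} and the statement about proportions. The carried subgroups form only $r$ commensurability classes, which gives the bound on $n(g,M')$. Finally, Section~\ref{sec:upper} did not assume that $G$ is geometrically finite.
\end{proof}

\section{The Lower Bound}\label{sec:lower}

Let $H'$ be as in Theorem~\ref{thm:lower}. After replacing it by $H'\cap\Gamma'$, we may assume that $H'<\Gamma'$. Write $H\cap H'=\langle\gamma\rangle$. Let $L$ be the axis of $\gamma$, and let $Q'$ be the convex hull of the limit set of $H'$. Like Masters~\cite{Mas} and Kahn--Markovi\'c~\cite{KM2}, we cut and reglue covers of the two surfaces along $\gamma$. To retain the exponential rate, we keep the cover of $H'$ fixed.

\subsection{Amalgamating Two Covers}
The next lemma is a form of the combination theorems of Gitik~\cite{Git} and Baker--Cooper~\cite{BC}. We include the proof because we need its last two assertions.

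\begin{lemma}\label{lem:amalgam}
There is $W>0$ with the following property. Let $F<H$ and $F'<H'$ be finite-index subgroups containing $\gamma$, such that $\dist(L,uL)\geq W$ for all $u\in(F\cup F')\setminus\langle\gamma\rangle$. Then $\Lambda=\langle F,F'\rangle$ is convex cocompact and is naturally isomorphic to $F*_{\langle\gamma\rangle}F'$. Moreover $\Lambda\cap H=F$, and every element of $\Lambda$ with the same translation length as $\gamma$ is conjugate in $\Lambda$ into $F$ or $F'$.
\end{lemma}

\begin{proof}
Since $H$ and $H'$ act cocompactly on $Q$ and $Q'$, and $\Gamma$ is discrete, $H\cap H'$ acts cocompactly on the set of points within distance $2$ of both hulls. So this set lies within some distance $D_1$ of $L$.

Let $Z$ be the tree of spaces for $F*_{\langle\gamma\rangle}F'$ whose vertex spaces are copies of $Q$ and $Q'$, glued along copies of $L$. The amalgam acts properly and cocompactly on $Z$, and there is an equivariant $1$-Lipschitz map $Z\to\HH^n$.

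Let $L_0,\dots,L_r$ be the images of the lines along a reduced edge path in the Bass--Serre tree. Take any $x_0\in L_0$ and $x_r\in L_r$. For $0<i<r$, let $x_i$ be the point of $L_i$ nearest to $L_{i-1}$. The segments $[x_i,x_{i-1}]$ and $[x_i,x_{i+1}]$ have length at least $W$, and they lie in the two different hulls attached along $L_i$. For $t\leq W$, the point at distance $t$ along the first segment is at distance at least $t-2$ from $L_i$. If the Gromov product $(x_{i-1}|x_{i+1})_{x_i}$ is at least $t$, then this point is within $2$ of the second segment. So, once $W>D_1+2$, all these Gromov products are at most $D_1+2$. For large $W$, the local-to-global principle for broken geodesics gives
\[
\dist(x_0,x_r)\geq\frac12\sum_{i=1}^r\dist(x_{i-1},x_i)\geq\frac{rW}2 .
\]

Thus $Z\to\HH^n$ is a quasi-isometric embedding. The amalgam is torsion-free, so it acts faithfully and convex cocompactly. An element that fixes no vertex of the tree has translation length at least $W/2$, which we may assume exceeds that of $\gamma$. An element of $\Lambda\cap H$ preserves $Q$, so it moves the vertex space of $F$ a finite Hausdorff distance in $Z$. It therefore preserves that vertex space, and lies in $F$.
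\end{proof}

Fix hyperbolic metrics on $\Sigma$ and on a closed surface $\Sigma'$ with group $H'$. Their universal covers are equivariantly quasi-isometric to $Q$ and $Q'$. Hence there is $W'$ such that the hypothesis of Lemma~\ref{lem:amalgam} holds whenever, in both covers, $\gamma$ is a simple closed geodesic with an embedded collar of width $W'$. Call a finite cover \emph{good} if $\gamma$ is such a geodesic and is non-separating.

We use Scott's theorem \cite{Sco}, in the following form (see also \cite{LR}). If $J$ is a finitely generated subgroup of a surface group, then any compact subset of the cover with group $J$ embeds in an intermediate finite cover whose group retracts onto $J$. Applied to $\langle\gamma\rangle<H'$, it gives a good cover of $\Sigma'$. Fix one, with group $F'$ and complexity $k'$.

\begin{lemma}\label{lem:family}
There is $d_0$ such that, for all large $d$, there are at least $\frac12(d!)^q$ good covers of $\Sigma$ of degree $d+d_0$. They can be chosen so that the subgroups $P<H$, obtained by cutting them along $\gamma$ and taking the fundamental group based on the left side of $\gamma$, are all distinct.
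\end{lemma}

\begin{proof}
Let $a=a_1$. Choose a conjugate $a'$ of $a$ whose axis in $\HH^2$ is very far from that of $\gamma$. Then $J=\langle\gamma,a'\rangle$ is the group of a pair of pants in which $\gamma$ and $a'$ are boundary curves, and in $\HH^2/J$ the curve $\gamma$ has an embedded collar of width $W'$ that misses $a'$. Scott's theorem gives a finite cover $\Sigma_0$, of degree $d_0$, in which this collar and $a'$ embed disjointly and the two curves are independent in homology. So their union does not separate $\Sigma_0$.

Take any subgroup of index $d$ in $H$ that contains $a$. The corresponding cover has a distinguished lift of $a$ of degree one. Cut it along this lift, cut $\Sigma_0$ along $a'$, and reglue crosswise. The result is a connected good cover of degree $d+d_0$. The group $P$ determines its convex core, which is the cut surface together with its map to $\Sigma$. So $P$ determines the subgroup we started with.

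It remains to count these subgroups. Let $\alpha\in\Sym(d)$. We have $\sum_\beta\chi([\alpha,\beta])=d!\,\chi(\alpha)^2/\chi(1)$. So by \eqref{eq:frob}, the number of homomorphisms $H\to\Sym(d)$ sending $a$ to $\alpha$ is
\[
(d!)^q\sum_\chi\frac{\chi(\alpha)^2}{\chi(1)^q}\geq2(d!)^q .
\]
At least half of all permutations have a fixed point, and only $o((d!)^{q+1})$ homomorphisms are intransitive. Hence at least $(1-o(1))(d!)^{q+1}$ transitive homomorphisms give $a$ a fixed point. A conjugacy class of subgroups arises from at most $d!$ of them. So at least $(1-o(1))(d!)^q$ subgroups of index $d$ contain $a$.
\end{proof}

Let $F$ be the group of one of these covers. Cut the surfaces of $F$ and $F'$ along $\gamma$, and glue the left side of each to the right side of the other. This gives a closed connected orientable surface of complexity
\[
N_d=q(d+d_0)+k' .
\]
Its Bass--Serre tree embeds in that of $F*_{\langle\gamma\rangle}F'$, and its vertex groups are quasiconvex subgroups of the vertex groups of the amalgam. By Lemma~\ref{lem:amalgam}, it defines a quasi-Fuchsian surface subgroup $G<\Gamma'$ with $G\cap H=P$. So the subgroups $G$ are all distinct. Each is exceptional, since it contains $\gamma$, is not contained in $H$, and $H$ is malnormal in $\Gamma_0$.

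\begin{lemma}\label{lem:conjugates}
At most $Cd$ of the $\Gamma'$-conjugates of $G$ contain $\gamma$. Hence the subgroups constructed above represent at least $(d!)^q/(Cd)$ conjugacy classes.
\end{lemma}

\begin{proof}
Suppose that $x^{-1}\gamma x\in G$. By Lemma~\ref{lem:amalgam}, this element fixes a vertex of the Bass--Serre tree of $G$. It is therefore represented by a closed geodesic of bounded length in one of the two cut surfaces. There are at most $Cd$ such geodesics. The $G$-conjugacy class of $x^{-1}\gamma x$ determines the double coset $Z_\gamma xG$, where $Z_\gamma$ is the centralizer of $\gamma$ in $\Gamma'$. This double coset yields at most $[Z_\gamma:\langle\gamma\rangle]<\infty$ conjugates $xGx^{-1}$.
\end{proof}

\subsection{Counting Maximal Surface Subgroups}
The stabilizer in $\Gamma'$ of the limit set of a quasi-Fuchsian surface subgroup $G$ is torsion-free and contains $G$ with finite index. It is therefore the group of a closed surface. Its orientation subgroup is the unique \emph{maximal} surface subgroup commensurable with $G$. Thus non-conjugate maximal subgroups give different commensurability classes.

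\begin{lemma}\label{lem:maximal}
The number of conjugacy classes of non-maximal exceptional quasi-Fuchsian subgroups of $\Gamma'$ of complexity $N$ is $O(N^24^{-N}\Phi(N))$.
\end{lemma}

\begin{proof}
Such a subgroup has index $j\geq2$ in an exceptional subgroup of complexity $m=N/j$, and $m\geq64q$. By \eqref{eq:Eprime} and \eqref{eq:subgroups}, each $j$ contributes $O(j\,\Phi(m)(j!)^m)$ classes. Using $j!\leq ej(j/e)^j$, we get
\[
\Phi(m)(j!)^m\leq\Phi(N)\,j^m\,(q/m)^{N-m}\leq\Phi(N)\,2^N\,64^{-N/2}.
\]
Now sum over $j\leq N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Given a large $g$, take the largest $d$ with $N_d\leq2g-2$. Then $2g-2-qd$ is bounded. By \eqref{eq:stirling} and Theorem~\ref{thm:main}, the numbers $(d!)^q$, $\Phi(N_d)$ and $s(g,M')$ agree up to factors polynomial in $g$. By Lemma~\ref{lem:maximal}, at least half of the classes given by Lemma~\ref{lem:conjugates} are maximal. Hence $n(g,M')\geq(d!)^q/(Cd)\geq g^{-B}s(g,M')$ for some $B$.
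\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
We may assume that $M$ is orientable. We first need two quasi-Fuchsian surface subgroups with infinite cyclic intersection. In a hyperbolic $3$-manifold, such a pair is given by two nearly geodesic surfaces that cross almost orthogonally along a closed geodesic. These are constructed in \cite[Section 4]{KM2} in the closed case, and in \cite[Section 3.3]{HRW}, using \cite{KW}, in the cusped case.

A closed arithmetic manifold of simplest type is admissible by \cite[Theorem 6.2]{BW}. In the quadratic space that defines it, choose two rational subspaces of signature $(2,1)$ that meet in a subspace of signature $(1,1)$. They give two closed totally geodesic surfaces. The orientation-preserving stabilizers of the two planes have infinite cyclic intersection.

Apply Theorems~\ref{thm:main} and~\ref{thm:lower} to this pair. Since $H$ has infinite index and is an intersection of finite-index subgroups, there are infinitely many choices of $\Gamma'$. For each, both $s(g,M')$ and $n(g,M')$ agree with
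\[
\Phi(2g-2)=\Big(\frac{g-1}{e(h-1)}\Big)^{2g-2}
\]
up to polynomial factors. This gives \eqref{eq:conj} with $C(M')=1/(e(h-1))$. The minimality of $h$ was shown in the proof of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
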